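# Determinant laws, Witt vectors, and two problems of Kollár on K-flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** K-flatness is the condition on families of divisors that defines the moduli functor of stable pairs over non-reduced bases. We prove Kollár's conjecture that it is a formal-local condition, in every dimension and characteristic. We also answer his question whether linear projections suffice to test it. They do in characteristic zero, and in residue characteristic $p$ when the multiplicities are less than $p$. At multiplicity $p$ they do not, even after any fixed Veronese embedding.

## 1. Introduction

### Definitions

Let $(A,\mathfrak m,k)$ be a Noetherian local ring with $k$ infinite. Over other bases, the notions below are defined by reduction to this case. Fix $N>d\ge1$.

A *family* is a coherent sheaf $F$ on $\mathbb P^N_A$, with scheme-theoretic support $Y$, such that the nonempty fibres of $Y$ have pure dimension $d$ and $F$ is $A$-flat at their generic points. The main example is $F=\mathcal O_D$, where $D$ is a relative Mumford divisor [K1, Definition 1].

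Let $\rho:Y\to\mathbb P^{d+1}_A$ be finite. On the open set where $\rho_*F$ is $A$-flat with Cohen–Macaulay fibres, its zeroth Fitting ideal defines a relative Cartier divisor. The schematic closure of this divisor is the *divisorial support* $\operatorname{DSupp}(\rho_*F)$. Call $\rho$ **good** if this closure is a relative Cartier divisor. The same definition applies, with $\widehat F_y$ in place of $F$, to a finite $\widehat A$-morphism
$$\operatorname{Spec}\widehat{\mathcal O}_{Y,y}\longrightarrow\operatorname{Spec}\widehat A[[X_1,\dots,X_{d+1}]].\tag{1}$$

Say that $F$ satisfies $(C_m)$ if every $\rho$ given by $d+2$ forms of degree $m$ without common zero on $Y$ is good. Following Kollár [K1, Definition 52], $F$ is

* **C-flat** if it satisfies $(C_1)$;
* **stably C-flat** if it satisfies $(C_m)$ for all $m\geq1$;
* **K-flat** if every finite $\rho:Y\to\mathbb P^{d+1}_A$ is good;
* **formally K-flat** if every finite morphism (1) is good, at every closed point $y$.

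### Previous results

Kollár proved that K-flatness equals stable C-flatness [K1, Theorem 55], and used this to construct the moduli of stable pairs over arbitrary bases of characteristic zero. He left two implications open (see also [K2, Chapter 7]).

1. Does K-flat imply formally K-flat? This is the open direction of [K1, Conjecture 56]. Kollár treated the case $d=1$.
2. Does C-flat imply stably C-flat? This is [K1, Question 57]. His evidence came from computations of first-order deformations of plane curves and seminormal curves.

I know of no later progress on either problem.

### New results

**Theorem A.** *For a family $F$, the following are equivalent.*

1. *$F$ is stably C-flat.*
2. *$F$ is K-flat.*
3. *$F_{A'}$ is formally K-flat for every local homomorphism $A\to A'$ of Noetherian local rings, in particular for $A'=A$.*
4. *$F_{A'}$ is formally K-flat for some flat such $A\to A'$ with algebraically closed residue field.*

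The new implication is (2)⇒(3), which proves the conjecture. We include proofs of the others.

Let $e=e(F)$ be the least positive integer such that $F_{\bar k}$ has Hilbert–Samuel multiplicity at most $e$ at all closed points outside a closed subset of dimension $\le d-2$. It is at most the degree of $F_{\bar k}$.

**Theorem B.** *Suppose that $F$ satisfies $(C_m)$ for one $m\ge1$, and that either*

*(i) $\operatorname{char}k=0$ or $\operatorname{char}k>e$; or*

*(ii) $m\ge(N-d)(e-1)$.*

*Then $F$ is K-flat. In particular, C-flatness equals K-flatness in characteristic zero.*

Thus, for the moduli of stable pairs in characteristic zero, it suffices to test linear projections in any one projective embedding.

**Theorem C.** *Let $k$ be algebraically closed of characteristic $p>0$. There are relative Mumford divisors $D$ on flat families of projective surfaces over Artinian local $k$-algebras, with $D_k$ generically smooth, of each of the following kinds.*

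1. *For any given $m$: $e(\mathcal O_D)=p$, and $\mathcal O_D$ satisfies $(C_1),\dots,(C_m)$ but is not K-flat.*
2. *$D\subset\mathbb P^4$ is a first-order deformation of a union of lines, and $\mathcal O_D$ is C-flat but not K-flat.*

So the threshold in Theorem B(i) is sharp for every prime, and a bound as in (ii) must depend on $N$.

### Method and credit

A finite projection to $d$-space gives a determinant on the functions on $Y$. This is a multiplicative polynomial law whose values may have poles, and K-flatness says that they have none. Viewing a family of cycles as a system of such laws is an idea of Rydh [R2], following Barlet and Angéniol in characteristic zero.

From Dotto, Moi and Patchkoria [DMP] we take the Witt vector viewpoint on such laws, in the simple form of the additive transfer and its ghost components. Our use of polarization parallels their principle that laws of degree less than $p$ are controlled by cross-effects. The transfer turns absence of poles into an additive condition, which can be tested on generators (§3).

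That settles one projection at a time. To vary the projection we use a closedness lemma (§4) and an exchange argument (§5).

Chow varieties of zero-cycles were already known to depend on the embedding in characteristic $p$, by work of Nagata and Neeman; see [N, R1]. This does not give Theorem C, since for $d=0$ every family is flat.

## 2. Characteristic polynomials and reductions

Since $k$ is infinite, a linear change of coordinates on the target puts any $\rho$ into one of two forms.

**Global case.** Dropping the last coordinate gives a finite map $\pi:Y\to\mathbb P^d_A$. Take a standard chart $\operatorname{Spec}P$, with $P=A[X_1,\dots,X_d]$. Let $\operatorname{Spec}R$ be its preimage, $M$ the module of sections of $F$ there, and $f\in R$ the last coordinate.

**Formal case.** Put $R=\widehat{\mathcal O}_{Y,y}$, with maximal ideal $\mathfrak n$, and $M=\widehat F_y$. The morphism is a tuple $(x,f)=(x_1,\dots,x_d,f)$ of elements of $\mathfrak n$, where $x$ is a system of parameters of $R/\mathfrak mR$. Then $R$ is finite over $P=\widehat A[[X_1,\dots,X_d]]$ via $X_i\mapsto x_i$.

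In both cases put $Q=P_{\mathfrak mP}$. Elements outside $\mathfrak mP$ are nonzerodivisors, so $P\subset Q$. The primes of $R$ over $\mathfrak mP$ are generic points of the closed fibre, so $M_Q=M\otimes_PQ$ is $A$-flat. As $Q/\mathfrak mQ$ is a field, the fibre criterion for flatness shows that $M_Q$ is free over $Q$. Put
$$\chi_f(T)=\det(T-f\mid M_Q)\in Q[T].$$
This polynomial depends only on the action of $f$ on $M$, and commutes with local base change of $A$. Call $f$ **pole-free** if $\chi_f\in P[T]$.

The next lemma is a form of Kollár's description of divisorial support.

**Lemma 2.1.** *The divisorial support is a relative Cartier divisor over $\operatorname{Spec}P$ if and only if $f$ is pole-free. In the global case this also holds over open subsets of $\operatorname{Spec}P$.*

*Proof.* In the formal case the Fitting subscheme is finite over $P$ and $T$ is topologically nilpotent on it, so we may work with $P[T]$ in place of $P[[T]]$. The presentation
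$$0\to M_Q[T]\xrightarrow{T-f}M_Q[T]\to M_Q\to0$$
shows that the Fitting ideal over $Q$ is $(\chi_f)$. The associated points of the relative Cartier divisor in the definition of DSupp are generic points of its fibres, so they lie over $\operatorname{Spec}Q$. Hence the divisorial support is $\operatorname{Spec}H$, where $H$ is the image of $P[T]\to Q[T]/(\chi_f)$.

If $\chi_f\in P[T]$, then $H=P[T]/(\chi_f)$, which is relative Cartier. Conversely, if $\operatorname{Spec}H$ is relative Cartier, it is $A$-flat with Cohen–Macaulay fibres. By miracle flatness and the fibre criterion, $H$ is finite locally free over $P$. The characteristic polynomial of $T$ on $H$ is $\chi_f$, so $\chi_f\in P[T]$. ∎

By the **Artinian setting** we mean that $A$ is Artinian and $k$ is algebraically closed. An element of a finite free $A$-module is *general* if its reduction lies in a suitable nonempty Zariski open set.

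**Lemma 2.2.** *In the Artinian setting, let $\rho:Y\to\mathbb P^{d+1}_A$ be finite.*

*(a) Suppose $y$ is closed and $\rho^{-1}(\rho(y))=\{y\}$. Then $\operatorname{DSupp}(\rho_*F)$ is relative Cartier at $\rho(y)$ if and only if the completion of $\rho$ at $y$ is good.*

*(b) If $\operatorname{DSupp}(\rho_*F)$ is relative Cartier outside a closed set of dimension $\le d-2$, then $\rho$ is good.*

*Proof.* (a) The completion of $\rho_*F$ at $\rho(y)$ is $\widehat F_y$. Here DSupp is the unique subscheme without embedded points that agrees generically with the Fitting subscheme. This description commutes with completion, and being relative Cartier can be checked after completion.

(b) By Lemma 2.1, the coefficients of $\chi_f$ are regular outside codimension two in $\operatorname{Spec}P$. Since $P$ is Cohen–Macaulay, they are regular. ∎

**Lemma 2.3.** *In the Artinian setting, let $\mathcal G$ be the affine space of $(d+2)$-tuples of forms of degree $m$. If the reductions of the good tuples in $\mathcal G(A)$ are dense in $\mathcal G_k$, then $(C_m)$ holds.*

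*Proof.* Take a tuple without common zero on $Y$. After a linear change, its first $d+1$ entries have no common zero. This persists on an affine neighbourhood $C\subset\mathcal G$ of the tuple.

We get a finite map $Y\times C\to\mathbb P^d\times C$. By the fibre criterion, the direct image of $F_C$ is locally free on an open set $U$ meeting every fibre over $C$. Restrict to a standard chart $\mathbb A^d\times C$, and let $\gamma\in\mathcal O(U)$ be a coefficient of the universal characteristic polynomial. Its restriction $\gamma(a)$ along $a\in C(A)$ is the corresponding coefficient for $a$. So it suffices to show that $\gamma$ is regular on $\mathbb A^d\times C$.

We induct along a composition series of $A$. Let $J'\subset J$ be ideals with $J/J'=k\epsilon$, and suppose $\gamma\equiv\gamma_0\pmod J$ with $\gamma_0$ regular. Then $\gamma-\gamma_0\equiv\epsilon\varphi\pmod{J'}$ for a unique $\varphi\in\mathcal O(U_k)$. For good $a$, the difference $\gamma(a)-\gamma_0(a)$ is a polynomial with coefficients in $J$. So $\varphi$ restricts to a polynomial on a dense set of fibres of $\mathbb A^d\times C_k\to C_k$.

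Suppose $\varphi$ has a pole along a prime divisor $E$. As $U$ meets every fibre, $E$ contains no fibre, so $E$ dominates $C_k$. The function $1/\varphi$ is regular and zero at the points of a dense open subset of $E$, and the image of that subset contains a nonempty open subset of $C_k$. On the fibres over the latter, $\varphi$ is not a polynomial. This is a contradiction. Hence $\varphi$ is regular, and $\gamma$ is regular modulo $J'$. ∎

**Lemma 2.4.** *Let $A$ be arbitrary. All homomorphisms below are local.*

*(a) If $F$ satisfies $(C_m)$, so does $F_{A'}$ for every Artinian $A'$ with algebraically closed residue field.*

*(b) If $F_{A'}$ is formally K-flat for every Artinian $A'$ with residue field $\bar k$, then $F$ is formally K-flat.*

*(c) If $F_{A'}$ is formally K-flat for one flat $A\to A'$ with algebraically closed residue field, then $F$ is K-flat.*

*Proof.* (a) Good tuples over $A$ remain good over $A'$, by Lemma 2.1. Their reductions are dense because $k$ is infinite. Apply Lemma 2.3.

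(b) Work in the formal case, and write a coefficient of $\chi_f$ as $g/h$ with $g\in P$ and $h\in P\setminus\mathfrak mP$. For each $i$ there is a flat local extension $A/\mathfrak m^i\to A'$ with $A'$ Artinian and residue field $\bar k$ [EGA, $0_{\rm III}$, 10.3.1]. The ring $P'=A'[[X_1,\dots,X_d]]$ is faithfully flat over $P/\mathfrak m^iP$.

The module $M\otimes_PP'$ is the direct sum of the completions of $F_{A'}$ at the points above $y$. The image of $\chi_f$ is the product of the characteristic polynomials of these summands, so it lies in $P'[T]$. Thus $g\in hP'$, and so $g\in hP+\mathfrak m^iP$. Krull's intersection theorem gives $g\in hP$.

(c) Work in the global case. Let $w$ be a closed point of $\mathbb P^d_k$, and choose a rational point above it over the residue field of $A'$. Lift its coordinates to $a_i\in A'$. The ring $P'=\widehat{A'}[[X_1-a_1,\dots,X_d-a_d]]$ is faithfully flat over $\mathcal O_{\mathbb P^d_A,w}$.

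Again $M\otimes_PP'$ is a direct sum of completions of $F_{A'}$. On each summand, $f$ is a constant from $A'$ plus an element of the maximal ideal. Hence $\chi_f\in P'[T]$, and by faithful flatness its coefficients are regular at $w$. Every point of $\mathbb P^d_A$ specializes to some such $w$, so $\rho$ is good. ∎

## 3. The determinant law on Witt vectors

In this section $P\subset Q$ are any commutative rings, $E$ is a free $Q$-module of rank $r\ge1$, and $R$ is a commutative $P$-algebra with a $P$-algebra map $R\to\operatorname{End}_Q(E)$. As before, $f\in R$ is pole-free if its characteristic polynomial lies in $P[T]$.

The determinant is a multiplicative polynomial law $\delta:R\to Q$ of degree $r$. Let $W$ denote big Witt vectors for the truncation set $\{1,\dots,r\}$. The additive group of $W(B)$ is the multiplicative group of series $1+tB[t]$ modulo $t^{r+1}$. The elements $V_i[b]$ and the ghost components $w_i$ are given by
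$$V_i[b]=1-bt^i,\qquad -t\,u'(t)/u(t)=\sum_{i=1}^r w_i(u)t^i.$$

By [DMP, Theorem A], $\delta$ induces a multiplicative law $W(\delta)$ whose ghost components are $\delta$. We need only its linear term at $1$, the transfer, which can be defined directly:
$$\tau:W(R)\to W(Q),\qquad \tau(u)=\det u(t).$$
The map $\tau$ is additive because $\delta$ is multiplicative. For $a\in P$ and $f\in R$ we have
$$\tau(V_i[af])=\det(1-at^if),\qquad w_i(\tau(u))=\operatorname{Tr}(w_i(u)).\tag{2}$$
The second identity is Jacobi's formula for the derivative of a determinant. An element $f$ is pole-free exactly when $\tau([f])$ lies in the subgroup $W(P)$.

**Proposition 3.1.** *Suppose $z_1,\dots,z_n$ generate $R$ as a $P$-algebra. Every element of $R$ is pole-free in each of the following cases.*

*(i) $r!$ is invertible in $P$, and all $\mathbb Z$-linear combinations of the $z_j$ are pole-free.*

*(ii) All monomials in the $z_j$ of degree at most $\max(1,n(r-1))$ are pole-free.*

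This corresponds to known results on generators of multisymmetric functions, due to Fleischmann, Briand, Vaccarino and Rydh; see [R1]. The transfer gives a short proof.

*Proof.* Replace $R$ by its image in $\operatorname{End}_Q(E)$. Pole-free elements then satisfy their Cayley–Hamilton equations in $R$. We show that $\tau(W(R))\subset W(P)$.

(ii) By Cayley–Hamilton for the $z_j$, the monomials $b$ with all exponents less than $r$ span $R$ over $P$. They are pole-free. Successive approximation modulo powers of $t$ shows that the elements $V_i[ab]$, with $a\in P$, generate the group $W(R)$. By (2), $\tau$ maps them into $W(P)$.

(i) The top cross-effect of the $i$-th power map is
$$i!\,z_{j_1}\cdots z_{j_i}=\sum_{I\subset\{1,\dots,i\}}(-1)^{i-|I|}\Big(\sum_{l\in I}z_{j_l}\Big)^i.$$
So each monomial of degree $i\le r$ is a $P$-linear combination of powers $\ell^i$ of pole-free linear forms $\ell$.

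For $i=r$, Cayley–Hamilton expresses these powers through monomials of lower degree. Hence the monomials of degree less than $r$ span $R$, and so do the powers $\ell^i$ with $0\le i<r$. These have trace in $P$, so $\operatorname{Tr}(R)\subset P$.

By (2), every ghost component of every $\tau(u)$ lies in $P$. Since $r!$ is invertible, the ghost maps of $P$ and $Q$ are bijective. Therefore $\tau(u)\in W(P)$. ∎

## 4. Proof of Theorem A

Work in the Artinian setting. Fix a closed point $y\in Y$, and let $R,\mathfrak n,M$ be as in the formal case.

**Lemma 4.1 (closedness).** *Let $g$ be a $(d+1)$-tuple in $\mathfrak n$ defining a finite morphism (1). If $g$ is an $\mathfrak n$-adic limit of good tuples $g^\nu$, then $g$ is good.*

*Proof.* Apply the same linear change to all the tuples, so that $g=(x,f)$ with $x$ a system of parameters. Write $g^\nu=(x^\nu,f^\nu)$.

The ideal $J=(\mathfrak m,x)R$ is $\mathfrak n$-primary. For large $\nu$ the entries of $x^\nu-x$ lie in $\mathfrak nJ$, so $(\mathfrak m,x^\nu)R=J$ by Nakayama's lemma. Let $\mathfrak p$ be the maximal ideal of $P=A[[X_1,\dots,X_d]]$. Regard $M$ as a $P$-module via $x$, and write $M^\nu$ for $M$ regarded as a $P$-module via $x^\nu$. Then
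$$\mathfrak p^aM^\nu=J^aM\quad\text{for all }a.\tag{3}$$
The rank of the free module $M^\nu_Q$ is the multiplicity of $M/\mathfrak mM$ with respect to $J$. So it equals the rank $r$ of $M_Q$.

Choose a row $\mu=(\mu_1,\dots,\mu_s)$ of generators of $M$ over $P$ such that $\mu'=(\mu_1,\dots,\mu_r)$ is a basis of $M_Q$. By (3), $\mu$ also generates $M^\nu$. There are matrices over $P$,
$$L=\begin{pmatrix}L_1\\L_2\end{pmatrix}\text{ of size }s\times(s-r),\qquad E=\begin{pmatrix}E_1\\E_2\end{pmatrix}\text{ of size }s\times r,$$
whose upper blocks have $r$ rows, such that
$$\mu L(x)=0,\qquad f\mu'=\mu E(x),\qquad \Delta:=\det L_2\notin\mathfrak mP.$$
To obtain $L$, express $\mu_{r+1},\dots,\mu_s$ in the basis $\mu'$ and clear denominators.

The errors $\mu L(x^\nu)$ and $f^\nu\mu'-\mu E(x^\nu)$ tend to zero. By (3), their entries are combinations of the $\mu_i$ in $M^\nu$ with coefficients tending to zero in $P$. Absorbing these coefficients, we get matrices $L^\nu\to L$ and $E^\nu\to E$ with
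$$\mu L^\nu(x^\nu)=0,\qquad f^\nu\mu'=\mu E^\nu(x^\nu).$$

Since $\mathfrak mP$ is closed, $\Delta^\nu=\det L_2^\nu$ is a unit of $Q$ for large $\nu$. So $\mu'$ generates $M^\nu_Q$. As this module is free of rank $r$, $\mu'$ is a basis. In it, $f^\nu$ has matrix $E_1^\nu-L_1^\nu(L_2^\nu)^{-1}E_2^\nu$. Its characteristic polynomial $\chi^\nu$ therefore satisfies
$$\Delta^\nu\chi^\nu=\Theta^\nu:=\det\begin{pmatrix}T-E_1^\nu&L_1^\nu\\-E_2^\nu&L_2^\nu\end{pmatrix}\in P[T].$$
Likewise $\Delta\chi_f=\Theta$, where $\Theta^\nu\to\Theta$ coefficientwise.

By hypothesis $\chi^\nu\in P[T]$. Hence
$$\Theta-\Delta\chi^\nu=(\Theta-\Theta^\nu)+(\Delta^\nu-\Delta)\chi^\nu\longrightarrow0.$$
The ideal $\Delta P$ is closed, so $\Theta\in\Delta P[T]$. Thus $\chi_f\in P[T]$. ∎

Choose coordinates $Z_0,\dots,Z_N$ with $y=(1:0:\dots:0)$, and put $z_i=Z_i/Z_0$. Then $R$ is a quotient of $A[[z_1,\dots,z_N]]$.

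**Proposition 4.2.** *In the Artinian setting, a stably C-flat family is formally K-flat.*

*Proof.* Let $g$ define a finite morphism (1), and lift its entries to power series in $z$. For $\nu\geq1$, let $g_i^\nu$ be the part of $g_i$ of degree less than $\nu$, plus a general form $H_i(z)$ of degree $\nu$. Put $G_0=Z_0^\nu$ and $G_i=Z_0^\nu g_i^\nu$.

For a closed point $y'\ne y$ of $Y$, the equations $G_1(y')=\dots=G_{d+1}(y')=0$ impose $d+1$ independent affine-linear conditions on the reductions of the $H_i$. Since $\dim Y=d$, for general $H_i$ the only common zero of $G_1,\dots,G_{d+1}$ on $Y$ is $y$.

The morphism $(G_0:\dots:G_{d+1})$ is good by $(C_\nu)$. By Lemma 2.2(a), $g^\nu$ is good. Since $g^\nu\to g$, Lemma 4.1 applies. ∎

*Proof of Theorem A.* Assume (1), and let $A\to A'$ be local. By Lemma 2.4(a) and Proposition 4.2, $F$ becomes formally K-flat over every Artinian local $A'$-algebra whose residue field is an algebraic closure of that of $A'$. Lemma 2.4(b), applied to $F_{A'}$, gives (3).

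A flat local Noetherian extension of $A$ with residue field $\bar k$ exists [EGA, $0_{\rm III}$, 10.3.1], so (3)⇒(4). The implication (4)⇒(2) is Lemma 2.4(c), and (2)⇒(1) is immediate. ∎

## 5. Proof of Theorem B

First work in the Artinian setting, under the hypotheses of Theorem B. Use the coordinates $z_i$ at a closed point $y$, as above.

Call a $d$-tuple $x$ in the maximal ideal of $A[[z]]$ **transverse** if the linear parts of its reduction have no common zero on the projectivized tangent cone of $Y_k$ at $y$. This is a nonempty open condition on the linear parts. It has two consequences.

* The tuple $x$ generates a reduction of the maximal ideal of $R/\mathfrak mR$. So it is a system of parameters, and the rank of $M_Q$ is the multiplicity of $F_k$ at $y$.
* The linear parts are independent, because the projectivized tangent cone has dimension $d-1$. By Nakayama's lemma, some $N-d$ of the $z_i$ generate $R$ as a $P$-algebra.

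**Proposition 5.1 (exchange).** *Suppose $F_k$ has multiplicity at most $e$ at $y$. Then $(x,f)$ is good for every transverse $x$ and every $f\in\mathfrak n$.*

*Proof.* Let $\mathcal V$ be the $A$-module of polynomials in $z$ of degree at most $m$ without constant term. We first prove:

$(*)$ If $x'$ is transverse and $(x',v)$ is good for general $v\in\mathcal V$, then $(x',f)$ is good for all $f\in\mathfrak n$.

Form characteristic polynomials with respect to $x'$, and let $r\le e$ be the rank. Take any $v\in\mathcal V$ and a general $v_0$. The element $v+\lambda(v_0-v)$ is pole-free for all $\lambda\in A$ outside finitely many residue classes. Its characteristic polynomial is a polynomial in $\lambda$ of degree at most $r$. Interpolating at $r+1$ values with distinct residues shows that $v$ is pole-free.

Thus all of $\mathcal V$ is pole-free. Proposition 3.1 with $n=N-d$ now gives $(*)$. Its two cases correspond to the two cases of Theorem B.

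Now fix a transverse $x$. For $0\le j\le d$ we prove:

$(S_j)$ The tuple $(x_1,\dots,x_j,v_{j+1},\dots,v_{d+1})$ is good for general $(v_{j+1},\dots,v_{d+1})\in\mathcal V^{d+1-j}$.

The linear system $Z_0^m\mathcal V$ has base locus $\{y\}$. So $d+1$ general members have no other common zero on $Y$. Taking $G_0=Z_0^m$, we get $(S_0)$ from $(C_m)$ and Lemma 2.2(a).

Assume $(S_j)$ with $j<d$. For general $v_{j+1},\dots,v_d$, the tuple
$$x'=(x_1,\dots,x_j,v_{j+1},\dots,v_d)$$
is transverse. Indeed, the condition is open, and it holds when $v_i$ is the linear part of $x_i$. For general such $x'$, statement $(S_j)$ also says that $(x',v)$ is good for general $v$. By $(*)$, the tuple $(x',x_{j+1})$ is good.

Goodness is defined by the divisorial support, so it is invariant under permuting all $d+1$ entries. Moving $x_{j+1}$ into position $j+1$ gives $(S_{j+1})$.

Finally, $(S_d)$ and $(*)$ give the proposition. ∎

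*Proof of Theorem B.* Stay in the Artinian setting. Let $\Sigma\subset Y$ be the closed set where $F$ fails to be $A$-flat with Cohen–Macaulay fibre. It has dimension at most $d-1$. On each of its $(d-1)$-dimensional components choose a closed point $y_i$ where $F_k$ has multiplicity at most $e$.

Fix $m'\ge1$, and let $\rho$ be given by general forms $G_0,\dots,G_{d+1}$ of degree $m'$. They have no common zero on $Y$, and for each $i$ the following hold.

* $\rho^{-1}(\rho(y_i))=\{y_i\}$. Indeed, for $y'\neq y_i$, linear dependence of $G(y')$ and $G(y_i)$ is a condition of codimension $d+1$.
* $G_0(y_i)\ne0$, and $G_1/G_0,\dots,G_d/G_0$ become transverse at $y_i$ after subtracting constants. Indeed, forms of degree $m'$ realize arbitrary 1-jets.

By Proposition 5.1 and Lemma 2.2(a), $\operatorname{DSupp}(\rho_*F)$ is relative Cartier at each $\rho(y_i)$. It is also relative Cartier outside $\rho(\Sigma)$. Its non-Cartier locus is therefore a closed subset of $\rho(\Sigma)$ missing all the $\rho(y_i)$, so it has dimension at most $d-2$.

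By Lemma 2.2(b), $\rho$ is good. By Lemma 2.3, $(C_{m'})$ holds. So $F$ is stably C-flat, and hence formally K-flat.

For arbitrary $A$, take a flat local extension $\widetilde A$ with residue field $\bar k$. Over every Artinian local $\widetilde A$-algebra with residue field $\bar k$, the family satisfies $(C_m)$ by Lemma 2.4(a), and has the same $e$. So it is formally K-flat there. By Lemma 2.4(b), $F_{\widetilde A}$ is formally K-flat. By Lemma 2.4(c), $F$ is K-flat. ∎

## 6. Proof of Theorem C

In both examples $A$ is an Artinian local $k$-algebra. We construct $D\subset\mathbb P^N_A$ as the schematic closure of a disjoint union of copies of $\mathbb A^1_A$, which we call branches. The closure adds the single point $o=(1:0:\dots:0)$.

Such a $D$ is a relative Mumford divisor. To see this, take $N-2$ general forms of large degree in its ideal. They cut out a complete intersection surface that is flat over $A$ and smooth at the generic points of $D$. On it, $D$ is relative Cartier outside a finite set and has no embedded points.

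**The test for $(C_\mu)$.** By Lemma 2.3 it suffices to treat general forms $G_0,G_1,G_2$ of degree $\mu$ with coefficients in $k$. We may assume that $G_0(o)\ne0$ and $\rho^{-1}(\rho(o))=\{o\}$. After subtracting multiples of $G_0$, we may also assume $G_1(o)=G_2(o)=0$.

Since $D\setminus\{o\}$ is smooth over $A$, Lemma 2.2(a) reduces us to showing that $v=G_2/G_0$ is pole-free at $o$ with respect to the parameter $u=G_1/G_0$. Here $M_Q$ is the ring of functions on the punctured spectrum of $\widehat{\mathcal O}_{D,o}$. It is a product of copies of $A((t))$, one for each branch.

### 6.1. Multiplicity $p$

Given $m$, put
$$\kappa=3(m+1)(p-1),\quad b=(m+1)\kappa,\quad c=b+m+1,\quad n=c(p-1)+1.$$
Let $A=k[\epsilon_1,\dots,\epsilon_n]/(\epsilon_1^2,\dots,\epsilon_n^2)$. Every $a\in\mathfrak m$ satisfies $a^p=0$.

For $j\in\mathbb F_p$, define the $j$-th branch in $\mathbb P^{n+4}_A$ by
$$(s:t)\longmapsto\big(s^c:s^{c-1}t:st^{c-1}:t^c:jt^c:\epsilon_1s^{c+1}/t:\dots:\epsilon_ns^{c+1}/t\big),\qquad t\ne0.$$
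These are disjoint closed embeddings into the chart where the fourth coordinate is nonzero. The reduced curve consists of $p$ smooth curves meeting only at $o$, so $e=p$. Near $o$ we set $s=1$.

**$D$ is not K-flat.** Take $t$ as parameter. Let $\eta$ and $z_i$ be the coordinates equal to $jt^c$ and $\epsilon_i/t$ on branch $j$. Then
$$\operatorname{Tr}(\eta^{p-1}z_1\cdots z_n)=\sum_{j\in\mathbb F_p}j^{p-1}\,\epsilon_1\cdots\epsilon_n\,t^{c(p-1)-n}=-\frac{\epsilon_1\cdots\epsilon_n}{t}.$$
This has a pole. So $D$ is not formally K-flat, and by Theorem A it is not K-flat.

**$D$ satisfies $(C_\mu)$ for $\mu\le m$.** Take $G_0,G_1,G_2$ as in the test. By generality, $u$ is a uniformizer on each reduced branch at $o$.

Let $g_{ij}$ be the restriction of $G_i$ to branch $j$. Then
$$g_{ij}\in t^{-m}A[t],\qquad g_{ij}-g_{i0}\in t^{c-m}A[t],$$
and the coefficients of negative powers of $t$ lie in $\mathfrak m$.

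Write $A=k\oplus\mathfrak m$. Let $\mathfrak a$ be the ideal generated by the $\mathfrak m$-components of the coefficients of $t^{-m},\dots,t^0$ in $g_{00},g_{10},g_{20}$. It has $3(m+1)$ generators, each with zero $p$-th power, so $\mathfrak a^{\kappa+1}=0$. Therefore the ring
$$B=A[[t]]\,[\,t^{-m-1}\mathfrak a\,]\subset A((t))$$
is finite over $k[[t]]$, and
$$t^bB\subset A[[t]].\tag{4}$$
The ideal $\mathfrak b\subset B$ generated by $\mathfrak m$ and $t^{-m-1}\mathfrak a$ is nilpotent, and $B/\mathfrak b=k[[t]]$.

By construction $g_{0j}\in B^\times$ and $g_{1j},g_{2j}\in tB$. So on branch $j$ we have $u=t\omega_j$ and $v=v_j$, where
$$\omega_j\in B^\times,\qquad v_j\in B,\qquad \omega_j\equiv\omega_0,\quad v_j\equiv v_0\pmod{t^bB}.$$

The substitution $\sigma_j:t\mapsto t\omega_j$ is an $A$-algebra endomorphism of $B$. It is bijective modulo $\mathfrak b$, and $\sigma_j(\mathfrak b)B=\mathfrak b$. As $\mathfrak b$ is nilpotent, $\sigma_j$ is surjective. As $B$ is Noetherian, $\sigma_j$ is an automorphism of $B$, and hence of $B[1/t]=A((t))$.

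All the $\sigma_j$ preserve $t^bB$ and induce the same automorphism of $B/t^bB$. So the elements $\varphi_j=\sigma_j^{-1}(v_j)\in B$ are congruent modulo $t^bB$. Writing $t$ also for the variable of $P$, we get
$$\chi_v(T)=\prod_{j\in\mathbb F_p}(T-\varphi_j)\equiv(T-\varphi_0)^p=T^p-\varphi_0^p\pmod{t^bB[T]}.$$
The polar coefficients of $\varphi_0$ lie in $\mathfrak m$, so $\varphi_0^p\in A[[t]]$. By (4), $\chi_v\in A[[t]][T]$. This proves part 1.

### 6.2. A first-order example

Let $A=k[\epsilon]/(\epsilon^2)$ and $q=3(p-1)$. For each point of $\mathbb P^2(\mathbb F_p)$ choose a representative $a\in\mathbb F_p^3$. Define a branch in $\mathbb P^4_A$ by
$$(s:t)\longmapsto(s:ta_1:ta_2:ta_3:\epsilon s^{q+1}/t^q),\qquad t\ne0.$$

For a form $h(Z_1,Z_2,Z_3)$ of degree $q$, summing over the chosen representatives gives
$$\sum_ah(a)=\text{the coefficient of }(Z_1Z_2Z_3)^{p-1}\text{ in }h.\tag{5}$$
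Indeed, the sum over all of $\mathbb F_p^3$ is $p-1$ times the left side. Also $\sum_{\lambda\in\mathbb F_p}\lambda^i$ is $-1$ when $i$ is a positive multiple of $p-1$, and is $0$ otherwise.

**$D$ is not K-flat.** Choose a linear form $\ell$ over $k$ with $\ell(a)\ne0$ for all $a$, and take $u=\ell(z_1,z_2,z_3)$ as parameter. Put $h=z_1^{p-1}z_2^{p-1}z_3^{p-2}$. On branch $a$ we have $z_4h=\epsilon h(a)\ell(a)/u$. By (5),
$$\operatorname{Tr}(z_4h)=\epsilon\,\ell(0,0,1)/u.$$
This has a pole, so Theorem A shows that $D$ is not K-flat.

**$D$ is C-flat.** In the test we may write
$$G_0=Z_0+\ell_0+b_0Z_4,\qquad G_i=\ell_i+b_iZ_4\quad(i=1,2),$$
where the $\ell_i$ are linear in $Z_1,Z_2,Z_3$ and $\ell_1(a)\neq0$ for all $a$.

On branch $a$ put $\lambda_i=\ell_i(a)$. Modulo $\epsilon$ we have $1/G_0=1-\lambda_0u/\lambda_1$ and $1/t=\lambda_1/(uG_0)$. Hence $v=\alpha_a+\epsilon\beta_a$, where
$$\alpha_a=\frac{\lambda_2}{\lambda_1}u,\qquad\beta_a=(b_2\lambda_1-b_1\lambda_2)\,\lambda_1^{q-1}u^{-q}\Big(1-\frac{\lambda_0}{\lambda_1}u\Big)^{q+1}.$$
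It follows that
$$\det(1-Tv)=\prod_a(1-T\alpha_a)\cdot\Big(1-\epsilon\sum_{j\ge0}T^{j+1}\sum_a\beta_a\alpha_a^j\Big).$$
So it suffices to show that each $\sum_a\beta_a\alpha_a^j$ has no pole. For $i+j<q$, its coefficient of $u^{i+j-q}$ is
$$(-1)^i\binom{q+1}{i}\sum_a\big((b_2\ell_1-b_1\ell_2)\,\ell_0^i\,\ell_1^{q-1-i-j}\,\ell_2^j\big)(a).$$

The form being summed is a combination of products $\ell_0^i\ell_1^{i'}\ell_2^{i''}$ with $i+i'+i''=3(p-1)$. If some exponent is at least $p$, the product lies in $(Z_1^p,Z_2^p,Z_3^p)$, and its sum vanishes by (5). Otherwise $i=p-1$, and then
$$\binom{q+1}{i}=\frac{(2p)(2p+1)\cdots(3p-2)}{(p-1)!}\equiv0\pmod p.$$
All polar coefficients therefore vanish, so $v$ is pole-free. This proves part 2. ∎

## References

[DMP] E. Dotto, K. Moi, I. Patchkoria, *Witt vectors, polynomial maps, and real topological Hochschild homology*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

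[EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique III*, Publ. Math. IHÉS 11 (1961).

[K1] J. Kollár, *Families of divisors*, arXiv:1910.00937.

[K2] J. Kollár, *Families of varieties of general type*, Cambridge University Press, 2023.

[N] A. Neeman, *Zero cycles in $\mathbb P^n$*, Adv. Math. 89 (1991).

[R1] D. Rydh, *A minimal set of generators for the ring of multisymmetric functions*, Ann. Inst. Fourier 57 (2007); arXiv:0710.0470.

[R2] D. Rydh, *Families of cycles and the Chow scheme*, doctoral thesis, KTH, 2008.
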